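\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\calB}{\mathcal B}
\newcommand{\calD}{\mathcal D}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Imag}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
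\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}

\title{Large Divisors of the Point Counts of an Elliptic Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve defined over a number field. The Chebotarev density theorem says how often a fixed integer $n$ divides $|E(\FF_\p)|$. We prove an unconditional bound that holds for all $n$ at once: the number of $\p$ of norm at most $x$ for which $n$ divides $|E(\FF_\p)|$ is $O(x^{1+\eps}n^{-1/3})$. For primes $n$ near $x^{1/2}$, a power saving appears to be new even under the generalized Riemann hypothesis. The proof uses no $L$-functions. We construct many abelian varieties isogenous to a power of $E$ that impose independent conditions on modular forms, and show that they have few reductions at each prime being counted.
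\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $A$ be a non-zero abelian variety over a number field $K$. For $x\geq 2$, let $\Sigma_A(x)$ be the set of primes $\p$ of $K$ of norm at most $x$ at which $A$ has good reduction. For an integer $n\geq 1$, define
\[
\pi_A(x;n):=\#\{\p\in\Sigma_A(x):\ n \text{ divides } |A(\FF_\p)|\}.
\]
By the Chebotarev density theorem, the primes counted here have a density $\delta_A(n)$.

The divisors of these point counts carry a great deal of information. Hui \cite{Hu}, extending \cite{HP,Pe}, proved that the radicals of the $|A(\FF_\p)|$ determine a square-free abelian variety with connected monodromy groups up to isogeny. That proof fixes a divisor and then lets $\p$ vary. To understand the radical of an individual point count, one also has to control divisors as large as a power of $N(\p)$.

This is difficult already for an elliptic curve $E$ without complex multiplication. Effective forms of the Chebotarev theorem lose their strength by the time $n$ reaches $x^{1/2}$, even under the generalized Riemann hypothesis (GRH). Hasse's bound gives
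\begin{equation}\label{hasse}
\pi_E(x;n)\ll x^{3/2}/n,
\end{equation}
since there are at most $4x/n$ possible values of $|E(\FF_\p)|$ and each is taken $O(x^{1/2})$ times. This says nothing until $n$ exceeds $x^{1/2}$. Neither approach prevents a single prime of size $x^{1/2}$ from dividing most of the point counts up to $x$.

Our main theorem saves a fixed power of $n$ in every range. It will be proved in \S\ref{pfmain}.

\begin{theorem}\label{mainthm}
Let $E$ be an elliptic curve over a number field $K$, and let $\eps>0$. For all $x\geq 2$ and all integers $n\geq 1$, we have
\[
\pi_E(x;n)\ll \frac{x^{1+\eps}}{n^{1/3}},
\]
where the implicit constant depends only on $E$, $K$ and $\eps$.
\end{theorem}

For example, an integer of size $x^{1/2}$ divides only $O(x^{5/6+\eps})$ of the point counts. The next theorem, which we deduce in \S\ref{pfapps}, says that large repeated divisors and large common divisors are rare.

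\begin{theorem}\label{tails}
Let $E$ be an elliptic curve and $A$ a non-zero abelian variety over $K$. Fix $\eps>0$ and an integer $k\geq 4$. The following hold uniformly for $x\geq 2$ and $y\geq 1$.
\begin{enumerate}[(a)]
\item The number of $\p\in\Sigma_E(x)$ for which $m^k$ divides $|E(\FF_\p)|$ for some $m>y$ is $O(x^{1+\eps}y^{1-k/3})$.
\item The number of $(\p,\q)\in\Sigma_E(x)\times\Sigma_A(x)$ with $\gcd(|E(\FF_\p)|,|A(\FF_\q)|)>y$ is $O(x^{2+\eps}y^{-1/3})$.
\end{enumerate}
\end{theorem}

Any power saving for small moduli turns these bounds into asymptotic formulas. We say that $A$ \textbf{satisfies (C)} if there are constants $\theta<1$ and $\kappa\geq 0$ such that
\begin{equation}\tag{C}
\pi_A(x;n)=\delta_A(n)\li(x)+O(n^\kappa x^\theta)
\end{equation}
for all $x$ and $n$. This follows from GRH \cite{LO,Se}, and more generally from a common zero-free half-plane $\operatorname{Re}(s)>1-\delta$ for the Dedekind zeta functions of the division fields of $A$ \cite{FSW}. Such a half-plane has been announced for all number fields in a preprint contributed by Cureton and Thorner; see the introduction of \cite{FSW}. We do not rely on that announcement, and keep (C) as a hypothesis.

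\begin{theorem}\label{densities}
Suppose that the elliptic curve $E$ and the abelian variety $A$ satisfy {\rm(C)}, and let $k\geq4$. There is a $\sigma>0$ for which the following hold.
\begin{enumerate}[(a)]
\item The number of $\p\in\Sigma_E(x)$ for which $|E(\FF_\p)|$ is $k$-free is
\[
\Big(\sum_{m\geq 1}\mu(m)\delta_E(m^k)\Big)\li(x)+O(x^{1-\sigma}).
\]
\item The number of $(\p,\q)\in\Sigma_E(x)\times\Sigma_A(x)$ for which $|E(\FF_\p)|$ and $|A(\FF_\q)|$ are coprime is
\[
\Big(\sum_{n\geq 1}\mu(n)\delta_E(n)\delta_A(n)\Big)\li(x)^2+O(x^{2-\sigma}).
\]
\end{enumerate}
\end{theorem}

\begin{remarks}
One expects Theorem \ref{mainthm} to hold with $n$ in place of $n^{1/3}$. Our exponent is too small to treat square-free or cube-free point counts.

If $A$ is isogenous to a product of $g$ elliptic curves, then Theorem \ref{mainthm} gives $\pi_A(x;n)\ll x^{1+\eps}n^{-1/(3g)}$, since some divisor of $n$ of size at least $n^{1/g}$ divides the point count of a factor. We prove no such bound for simple abelian varieties of higher dimension.
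\end{remarks}

\subsection{Some previous results}\label{previous}
Let $E/\QQ$ be a curve without complex multiplication. Under GRH, the error term in (C) for prime $n$ is $O(n^{3/2}x^{1/2}\log(nx))$; see David and Wu \cite{DW}. The upper bound of Zywina \cite[\S2.2]{Zy}, applied over the field of definition of a subgroup of order $n$, replaces $n^{3/2}$ by $n$, which still gives no power saving at $n\asymp x^{1/2}$. Unconditionally, the Brun--Titchmarsh inequality of Thorner and Zaman \cite{TZ} reaches moduli of logarithmic size. A narrow zero-free half-plane reaches a small power of $x$.

The square-free values of $|E(\FF_p)|$ were counted by Cojocaru \cite{Co} for curves with complex multiplication, and on average over all curves by Akhtari, David, Hahn and Thompson \cite{ADHT}.

Several ideas in our proof are borrowed. Bounding a set of primes by the height of a number that they all divide is the idea behind Gallagher's larger sieve \cite{Ga} and the Elkies--Murty bound for supersingular primes \cite{El}. The number that we use is an interpolation determinant, as in Laurent \cite{La}, Bost \cite{Bo}, Heath-Brown \cite{HB} and Salberger \cite{Sa}. The abelian varieties come from the Kuga--Satake construction \cite{KS,De}. Proposition \ref{interp} is a quantitative relative of Masser's interpolation estimates on group varieties \cite{Ma2}.

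\subsection{Notation}
We view $K$ as a subfield of $\CC$. In \S\S\ref{background}--\ref{reductions}, the curve $E$ has no complex multiplication and $x$ is sufficiently large. Implicit constants, and the meaning of ``sufficiently large'', may depend on $E$, $K$ and any parameters declared to be fixed. They never depend on $n$ or $\p$. For a prime $p$, we set $\widehat\ZZ^p:=\prod_{p'\neq p}\ZZ_{p'}$ and $\Af^p:=\widehat\ZZ^p\otimes\QQ$. The dual of a quadratic lattice $S$ is denoted by $S^\vee$.

\subsection{Overview}
We work with principally polarized abelian varieties carrying two linear operators on their Lie algebras. In \S\ref{background}, we recall modular coordinates on the space of such objects and a subspace attached to a quadratic form.

In \S\ref{interpolation}, we prove an interpolation estimate for lattice points. In \S\ref{family}, we use it to construct a large set $\calR$ of objects, all isogenous to a power of $E$, that impose independent conditions on polynomials of degree about $x/n^{1/3}$.

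Now let $\p$ have prime norm $p$ and Frobenius trace $t$. If $|E(\FF_\p)|=nm$, then
\begin{equation}\label{relation}
t+nm-1\equiv 0\pmod p .
\end{equation}
The first of our two operators detects $t$ through the action of Frobenius on the tangent space. The second is modelled on the left side of (\ref{relation}). In \S\ref{reductions}, we use this to show that $\calR$ has at most $|\calR|/2$ distinct good reductions at each place over $\p$. So a non-zero determinant is divisible by a high power of every such $\p$, and in \S\ref{pfmain} the product formula bounds their number. Theorems \ref{tails} and \ref{densities} are proved in \S\ref{pfapps}.

\section{Background}\label{background}

\subsection{Periods}\label{periods}
Set $V:=H_1(E(\CC),\ZZ)$. Choose a basis $v_1,v_2$ of $V$ and identify $\Lie E_\CC$ with $\CC$ so that the period map $\varpi\colon V_\CC\to\CC$ sends $v_1$ to $1$. Put $\tau:=\varpi(v_2)$; it is transcendental by Schneider's theorem.

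A complex number is \textbf{moderate} if it is the value at $\tau$ of an integer polynomial of degree $O(1)$ with coefficients bounded by $x^{O(1)}$. A linear map $\ZZ^m\to\CC^k$ is moderate if its matrix entries are.

\begin{lemma}\label{masser}
A non-zero moderate number has absolute value at least $\exp(-(\log x)^4)$.
\end{lemma}

\begin{proof}
Masser \cite[Theorem I]{Ma1} proved that $|\tau-\alpha|\gg\exp(-(\log H)^{3+\eps})$ for all algebraic numbers $\alpha$ of bounded degree and height at most $H$. Apply this to the roots of the polynomial, which have height $x^{O(1)}$.
\end{proof}

Let $W\subseteq\End(V)$ be the lattice with basis
\[
w_1=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
w_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
w_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
For the form $(w,w'):=-\frac12\tr(ww')$, this basis is orthogonal with norms $1,-1,-1$. Note that $2\alpha-\tr\alpha\in W$ for every $\alpha\in\End(V)$.

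\begin{lemma}\label{lines}
If $\alpha,\alpha'\in W$ are non-zero and $\varpi\circ\alpha'=c\,\varpi\circ\alpha$ with $c\in\CC$, then $\alpha'\in\QQ\alpha$.
\end{lemma}

\begin{proof}
Since $\varpi$ is injective on $V_\QQ$, the maps $\alpha$ and $\alpha'$ have the same kernel. If it is non-zero, they are nilpotent $2\times2$ matrices with the same kernel and hence are proportional. Otherwise $c$ preserves $\QQ+\QQ\tau$, so $c\in\QQ$ and $\alpha'=c\alpha$.
\end{proof}

\subsection{Framed abelian varieties}\label{framed}
A \textbf{framed abelian variety} is a triple $(A,u,u')$, where $A$ is a principally polarized abelian variety and $u,u'$ are linear endomorphisms of $\Lie A$.

Fix a principally polarized complex abelian variety $A_0$. By Faltings and Chai \cite[Chapters IV and V]{FC}, the moduli stack of principally polarized abelian varieties of dimension $\dim A_0$ has a toroidal compactification, proper over $\ZZ$ and carrying a semi-abelian scheme $\mathcal G$. The Hodge line bundle $\omega$ has a power that descends to an ample bundle on the minimal compactification. Let $\mathcal X$ be the total space of $\End(\Lie\mathcal G)^{\oplus2}$.

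Choose a cusp form $F_0$ over $\ZZ$ that does not vanish at $A_0$. Let $X$ be the moduli space of complex framed abelian varieties with a symplectic level $3$ structure and $F_0\neq0$. It is smooth and affine. The functions on $X$ that do not depend on the level structure form a finitely generated ring over which $\mathcal O(X)$ is finite. This ring is spanned by functions defined over $\ZZ$, and each of these extends to $\mathcal X$ after multiplication by a power of $F_0$. So after replacing $F_0$ by a power, we obtain sections $F_0,\dots,F_s$ of some $\omega^{\otimes a_0}$ on $\mathcal X$, all vanishing over the boundary, such that
\begin{equation}\label{finite}
\mathcal O(X)\text{ is a finite module over }\CC[F_1/F_0,\dots,F_s/F_0].
\end{equation}

Suppose that $(A,u,u')$ is defined over a number field and $A$ is semistable. Use the N\'eron model at finite places and the Hodge metric at infinite places to define norms. Then
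\begin{equation}\label{local}
\|F_i(A,u,u')\|_v\leq C_v\max(1,\|u\|_v,\|u'\|_v)^{O(1)},
\end{equation}
where $C_v=1$ for finite $v$ and $C_v=O(1)$ for infinite $v$. Indeed, the $F_i$ are polynomials in $u,u'$ whose coefficients are integral vector-valued cusp forms, and cusp forms have bounded Hodge norm.

\subsection{Clifford algebras}\label{clifford}
Fix $d\geq1$ and set $L_0:=W\oplus\ZZ^d$, with the standard form on $\ZZ^d$. This is a unimodular lattice of signature $(d+1,2)$. Let $M$ be the Clifford algebra of $\ZZ^d$, with the convention $v^2=-(v,v)$, and let $\iota$ be its parity involution. Declare the standard monomials of $M$ to be orthonormal. Then $A_0:=E\otimes M\cong E^{2^d}$ is principally polarized, with homology lattice $\Lambda:=V\otimes M$.

Let $w+v\in L_0$ act on $\Lambda$ by $w\otimes\iota+1\otimes v$, where $v$ acts by left multiplication. Each $\xi\in L_0$ is then skew-adjoint for the symplectic form and satisfies $\xi^2=-(\xi,\xi)$. So $G:=\GSpin(L_0\otimes\QQ)$ acts on $\Lambda_\QQ$ by symplectic similitudes, and on $L_0\otimes\QQ$ by conjugation. A product $g=\xi_1\cdots\xi_{2j}$ has multiplier $\nu(g)=\prod(\xi_i,\xi_i)$, and it acts on $L_0\otimes\QQ$ as the product of the reflections in the $\xi_i$. The kernel of $G\to\SO(L_0\otimes\QQ)$ consists of the scalars.

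We will use the Cartan--Dieudonn\'e theorem in the following form: over a local ring in which $2$ is invertible, the orthogonal group of a unimodular lattice is generated by reflections in vectors of unit norm.

\begin{lemma}\label{lift}
Let $p$ be an odd prime and $g\in G(\Af^p)$. The lattice $g(L_0\otimes\widehat\ZZ^p)g^{-1}$ determines $g(\Lambda\otimes\widehat\ZZ^p)$ up to scaling by $\ZZ_{(p)}^\times$ and $O(1)$ possibilities.
\end{lemma}

\begin{proof}
At an odd prime, the Cartan--Dieudonn\'e theorem shows that an element stabilizing $L_0$ is a scalar times an element stabilizing $\Lambda$. At $2$, the stabilizer of $\Lambda$ has open image in $\SO(L_0\otimes\QQ_2)$, so finitely many of its cosets cover the compact group $\SO(L_0\otimes\ZZ_2)$. Finally, $(\Af^p)^\times=\ZZ_{(p)}^\times\cdot(\widehat\ZZ^p)^\times$.
\end{proof}

Let $\xi_0\in W_\CC$ be a nilpotent element with kernel $\ker\varpi$. Let $h\in W_\CC$ act as $-1$ on $\ker\varpi$ and as $+1$ on its complex conjugate. Then $\xi_0,h,\overline\xi_0$ is a basis of $W_\CC$, with $h$ orthogonal to the other two vectors. We have $\Lie A_0=\Lambda_\CC/\xi_0\Lambda_\CC$, and
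\begin{equation}\label{hacts}
h\text{ acts on }\Lie A_0=\Lie E\otimes M\text{ as }\iota .
\end{equation}

For an isotropic vector $\xi\in L_0\otimes\CC$ near $\xi_0$, the subspace $\xi\Lambda_\CC$ is Lagrangian. So $\Lambda_\CC/(\xi\Lambda_\CC+\Lambda)$ is a principally polarized abelian variety. Vectors orthogonal to $\xi$ anticommute with $\xi$, and hence $\xi^\perp/\CC\xi$ acts on its Lie algebra. This action is faithful, by the Clifford relation and the non-degeneracy of $\xi^\perp/\CC\xi$.

Let $\calD$ be a small neighborhood of $o:=(\CC\xi_0,0,0)$ in the manifold of triples $(\CC\xi,u,u')$ with $\xi$ isotropic and $u,u'\in\xi^\perp/\CC\xi$. We have just defined a holomorphic map $\calD\to X$. The derivative of $\xi\Lambda_\CC$ in a direction $\dot\xi\in\xi^\perp/\CC\xi$ is given by the action of $\dot\xi$ on the Lie algebra, so this map is an immersion.

To put coordinates on $\calD$, normalize representatives by
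\begin{equation}\label{chart}
(\xi,\overline\xi_0)=(\xi_0,\overline\xi_0),\qquad (u,\overline\xi_0)=(u',\overline\xi_0)=0.
\end{equation}
The components of $\xi,u,u'$ in $\CC h\oplus\CC^d$ then form a chart. We call them the \textbf{linear coordinates} on $\calD$.

\section{Interpolation on lattices}\label{interpolation}

\begin{definition}
Let $H\geq1$. A finite set $Z\subseteq\CC^k$ is \textbf{$H$-interpolating} if for each $z\in Z$ there is a polynomial of degree at most $H$, with coefficients at most $e^H$ in absolute value, that equals $1$ at $z$ and $0$ on the rest of $Z$.
\end{definition}

An affine change of variables with coefficients bounded by $\exp((\log x)^{O(1)})$ multiplies $H$ by at most $(\log x)^{O(1)}$. By a \textbf{body}, we mean a compact convex symmetric subset of $\RR^m$ of diameter $x^{O(1)}$, possibly with empty interior. The following result will be proved in \S\ref{pfinterp}.

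\begin{proposition}\label{interp}
Fix $m$, $k$ and $\eps>0$. Let $\lambda\colon\ZZ^m\to\CC^k$ be moderate, let $\calB$ be a body and let $T\geq1$. Suppose that
\begin{equation}\label{hyp}
\lambda(\calB\cap\ZZ^m)\text{ meets at least }T^{\codim U}\text{ cosets of each complex subspace }U\subseteq\CC^k.
\end{equation}
Then for some $C=O(1)$, the set $\lambda(C\calB\cap\ZZ^m)$ has a $Tx^\eps$-interpolating subset with at least $T^kx^{-\eps}$ elements.
\end{proposition}

\subsection{Localization}
The next lemma reduces interpolation on a body to interpolation on a smaller one.

\begin{lemma}\label{localize}
Suppose that $\lambda(\calB\cap\ZZ^m)$ spans $\CC^k$, and let $1\leq\rho\leq x$. There is a body $\calB'\subseteq\calB$ with the following properties.
\begin{enumerate}[(a)]
\item The set $\calB\cap\ZZ^m$ is covered by $O(\rho^k)$ translates of $\frac12\calB'$.
\item Let $Z'\subseteq\lambda(C\calB'\cap\ZZ^m)$ be $H$-interpolating, with $C=O(1)$. Then $\lambda((C+1)\calB\cap\ZZ^m)$ has a $\rho H(\log x)^{O(1)}$-interpolating subset $Z$ with $|Z|\geq|Z'|$. If $\calB\cap\ZZ^m$ and $\calB'\cap\ZZ^m$ have the same real span, then $|Z|\gg\rho^k|Z'|$.
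\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the real span of $\calB\cap\ZZ^m$, and replace $\calB$ by $\calB\cap\mathcal V$. By John's theorem, $\mathcal V$ has a Euclidean structure whose unit ball is comparable to $\calB$.

Pulling back by $\lambda$ embeds the dual of $\CC^k$ in $\mathcal V^*\otimes\CC$, where it inherits a Hermitian form and a symmetric bilinear form. By the Autonne--Takagi factorization, it has a basis that is orthonormal for the first and on which the second is diagonal with non-negative entries. The real and imaginary parts of the basis vectors are then pairwise orthogonal, and each real part is at least as long as the corresponding imaginary part. After rescaling, we get coordinates $\chi_1,\dots,\chi_k$ on $\CC^k$ with
\[
\chi_j\circ\lambda=X_j+i\sigma_jY_j,\qquad 0\leq\sigma_j\leq1,
\]
where the $X_j$ and those $Y_j$ with $\sigma_j\neq0$ are orthonormal linear forms on $\mathcal V$. The $\chi_j$ are $O(1)$ on $\lambda(\calB\cap\ZZ^m)$, which contains a basis with moderate determinant. By Lemma \ref{masser}, their coefficients are at most $\exp((\log x)^{O(1)})$.

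Define
\[
s_j:=\max(\sigma_j,1/\rho),\qquad \|z\|^2:=\sum_j\frac{\rho}{s_j}|\chi_j(z)|^2,\qquad \calB':=\{v\in\calB:\ \|\lambda(v)\|\leq1\}.
\]
If $\sigma_j\geq1/\rho$, the $j$-th term restricts $X_j$ and $Y_j$ to ranges of length about $(\sigma_j/\rho)^{1/2}$ and $(\sigma_j\rho)^{-1/2}$. Otherwise, it restricts only $X_j$, to a range of length about $1/\rho$. So $\vol\calB'\asymp\rho^{-k}\vol\calB$, and (a) follows by packing.

For (b), choose a maximal set $P\subseteq\calB\cap\ZZ^m$ whose images under $\lambda$ are at mutual distance at least $2C+2$ for $\|\cdot\|$. Put $Z:=\lambda(P)+Z'$, so that $|Z|=|P||Z'|$. By maximality, $|P|\gg|\calB\cap\ZZ^m|/|\calB'\cap\ZZ^m|$. When the lattice points of a symmetric convex body span, their number is comparable to its volume divided by the covolume. So $|P|\gg\rho^k$ if $\calB'\cap\ZZ^m$ spans $\mathcal V$.

It remains to interpolate on $Z$. Set $H_1:=H(\log x)^2$ and $c_j:=\rho H_1/s_j$. For $a\in\lambda(P)$, define
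\[
G_a(z):=\prod_j\exp\Big(-c_j\big(\chi_j(z)-\overline{\chi_j(a)}\big)^2-2c_j(\Imag\chi_j(a))^2\Big),\qquad
\phi(z):=2\sum_jc_j(\Imag\chi_j(z))^2.
\]
A direct computation, one factor at a time, gives
\begin{equation}\label{gauss}
|G_a(z)|e^{-\phi(z)}=\exp(-H_1\|z-a\|^2).
\end{equation}

Let $R_{z'}$ be the polynomial attached to $z'\in Z'$. Consider the square matrix whose columns are the functions $G_a(z)R_{z'}(z-a)e^{-\phi(z)}$ on $Z$, indexed by the points $a+z'\in Z$. We have $|R_{z'}(z-a)|\leq e^{H_1}$ on $Z$, and $|Z|\leq e^{H_1}$. By (\ref{gauss}), the diagonal entries have absolute value at least $e^{-C^2H_1}$. An off-diagonal entry vanishes if $z\in a+Z'$. Otherwise $\|z-a\|\geq C+2$, and the entry is at most $e^{-(C^2+3)H_1}$. So the matrix is diagonally dominant, and its inverse has entries $e^{O(H_1)}$. This remains true if each $G_ae^{-\phi}$ is changed by at most $e^{-(C^2+4)H_1}$ on $Z$.

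We use this freedom to replace $G_a$ by a polynomial. On $Z$, the number $\zeta:=\chi_j(z)-\overline{\chi_j(a)}$ satisfies $|\zeta|\ll1$ and $|\Imag\zeta|\ll s_j$. In the formula
\[
e^{-c_j\zeta^2}=(4\pi c_j)^{-1/2}\int_\RR e^{-t^2/4c_j}e^{it\zeta}\,dt,
\]
the range $|t|\geq C_1\rho H_1=C_1c_js_j$ contributes $O(\exp(-C_1^2c_js_j^2/16))$ when $C_1$ is large. Note that $c_js_j^2\geq H_1$. In the remaining range, replace $e^{it\zeta}$ by its Taylor polynomial of degree $C_2\rho H_1$ with $C_2$ large. Each factor of $G_ae^{-\phi}$ is at most $1$ in absolute value. So suitable constants $C_1,C_2$ give the required accuracy, with a polynomial in the $\chi_j$ of degree $O(\rho H_1)$ and coefficients $e^{O(\rho H_1)}$. Inverting the matrix and using $\phi\geq0$ proves (b).
\end{proof}

\subsection{Proof of Proposition \ref{interp}}\label{pfinterp}
We use induction on $k$, the case $k=0$ being trivial. Put $\rho:=x^\delta$, where $\delta>0$ is small in terms of $\eps,k,m$.

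Starting from $(\calB_0,T_0):=(\calB,T)$, we construct pairs $(\calB_i,T_i)$ satisfying (\ref{hyp}). We stop as soon as one of the following holds:
\begin{enumerate}[(i)]
\item $T_i\leq\rho^{k+2}$;
\item for some $U\neq0,\CC^k$, the set $\lambda(\calB_i\cap\ZZ^m)$ meets at most $\rho^{k+1}T_i^{\codim U}$ cosets of $U$.
\end{enumerate}
If neither holds, let $\calB_{i+1}$ be the body given by Lemma \ref{localize}, and set $T_{i+1}:=cT_i/\rho$ with $c>0$ a small constant. By part (a) of the lemma and taking differences, each count of cosets drops by a factor $O(\rho^k)$ at most. This gives (\ref{hyp}) for $U=0$. It gives (\ref{hyp}) for the other $U$ because (ii) fails. Since $T\leq x^{O(1)}$, we stop at some $i=O(1)$.

We claim that $\lambda(C\calB_i\cap\ZZ^m)$ then has a $T_i\rho^2$-interpolating subset with at least $T_i^k\rho^{-k(k+2)}$ elements. In case (i), take a single point.

Otherwise, take $U$ as in (ii) and replace it by the span of $U\cap\lambda(2\calB_i\cap\ZZ^m)$. This does not change the number of cosets met. The new $U$ is non-zero, since otherwise $T_i^k\leq\rho^{k+1}T_i^{k-1}$. Choose a basis of $\CC^k$ from $\lambda(2\calB_i\cap\ZZ^m)$ that begins with a basis of $U$, and multiply $\lambda$ by its adjugate matrix. The map stays moderate, and we may assume that $U=\CC^{k'}\times0$.

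The composite of $\lambda$ with the projection to $\CC^{k-k'}$ satisfies (\ref{hyp}) for $(\calB_i,T_i)$. For a proper subspace $U'$ of $U$, the pigeonhole principle gives a coset of $U$ in which $\lambda(\calB_i\cap\ZZ^m)$ meets at least $T_i^{\dim U/U'}\rho^{-k-1}$ cosets of $U'$. Taking differences, we find that the first $k'$ coordinates of $\lambda$ satisfy (\ref{hyp}) for $(2\calB_i\cap\lambda^{-1}(U),\,T_i\rho^{-k-1})$.

Apply the induction hypothesis to these two maps, with $\delta$ in place of $\eps$. We obtain a set $Z'\subseteq U$ and a set in $\CC^{k-k'}$, which we lift bijectively to a subset $Z''$ of $\lambda(C\calB_i\cap\ZZ^m)$. To isolate the point $z'+z''$ of $Z'+Z''$, multiply the polynomial of $z''$ by the polynomial of $z'$ translated by $z''$. So $Z'+Z''$ is $T_i\rho^2$-interpolating, and it has the claimed size.

Finally, apply Lemma \ref{localize}(b) $i$ times to return to $\calB_0$. The real span of the lattice points changes in at most $m$ of these steps. Since $\rho^iT_i\asymp T$, we obtain a $T\rho^3$-interpolating set with $\gg T^k\rho^{-k(k+m+2)}$ elements. This proves the proposition.

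\section{An independent family of framed abelian varieties}\label{family}

\subsection{Setup}\label{setup}
Fix $0<\eta<1/100$ and an integer $r\geq1$. We use \S\ref{framed} and \S\ref{clifford} with
\[
d:=r+c,\qquad c:=12(\lceil1/\eta\rceil+3).
\]
Set $q:=\lceil x^\eta\rceil$, and assume that $q^3\leq n\leq x^{3/4}$. Take a real number $1\leq\Delta\leq8x$, and define
\[
y:=\lceil q\Delta^{1/2}\rceil,\qquad B_1:=qx^{1/2},\qquad B_2:=qx/n,\qquad B_3:=q,\qquad \Omega:=y^3B_1B_2B_3.
\]
Let $\ell$ be a prime with $y\log x\leq\ell\leq4y\log x$, and let $Q$ be the power of $2$ with $x^2\leq Q<2x^2$.

\begin{definition}
A \textbf{datum} consists of an isometric embedding $f\colon W\to\ell^{-1}L_0$ and vectors $z_1,z_2,z_3\in\ell^{-1}\ZZ^d$ orthogonal to $f(W)$, such that
\[
f(w_i)=w_i+O(1/\log x)\qquad\text{and}\qquad|\ell z_k|\ll B_k.
\]
\end{definition}

To a datum we attach the point
\begin{equation}\label{point}
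\Big(\CC f(\xi_0),\ \frac{f(h)+z_1}{Q},\ \frac{z_1+nz_2-z_3}{Q}\Big)
\end{equation}
of $\calD$, and hence a framed abelian variety. These points tend uniformly to $o$ as $x\to\infty$. The goal of this section is the following result.

\begin{proposition}\label{independent}
There are a set $\calR$ of data and an integer $T\leq x^{1+3\eta}n^{-1/3}$ such that
\[
|\calR|\geq x^{-25}\big(\Omega x^{-\eta/2}\big)^r,
\]
and such that the matrix of values on $\calR$ of the monomials of degree $T$ in $F_0,\dots,F_s$ has rank $|\calR|$.
\end{proposition}

\subsection{One coordinate at a time}
For $\beta\in\ZZ^6$, put $\alpha:=-\beta_1w_1+\beta_2w_2+\beta_3w_3+\beta_4\in\End(V)$. Thus $\frac12\tr(\alpha w_i)=\beta_i$ for $i\leq3$. Define the moderate map
\[
\lambda\colon\ZZ^6\to\CC^3,\qquad \beta\mapsto\big(\varpi(\alpha v_1),\ \varpi(\alpha v_2),\ \beta_4+n\beta_5-\beta_6\big).
\]
Set $T_0:=q^2x/n^{1/3}$.

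\begin{lemma}\label{onecoord}
There is a set $Z\subseteq\ZZ^6$ with $|Z|\geq\Omega x^{-\eta/2}$ on which $\lambda$ is injective, and for which $\lambda(Z)$ is $T_0x^{\eta/2}$-interpolating. Its elements satisfy $|\beta_k|\ll y$ and $|\beta_{3+k}|\ll B_k$ for $1\leq k\leq3$.
\end{lemma}

\begin{proof}
Let $\calB$ be the box given by $|\beta_1|,\dots,|\beta_4|\leq B_1$, $|\beta_5|\leq B_2$ and $|\beta_6|\leq B_3$. It has $\asymp T_0^3$ lattice points, and $\lambda$ is injective on them since $2q<n$. We check that their image meets $\gg T_0^{\codim U}$ cosets of each line or plane $U$.

Let $\Pi:=\CC^2\times0$. Varying $\beta_4$ and $\beta_5$, we see that the third coordinate of $\lambda$ takes
\[
\gg\min(n,B_1)B_2=\min(qx,\,q^2x^{3/2}/n)\geq T_0
\]
values; here we used $q^3\leq n\leq x^{3/4}$. This settles $U=\Pi$.

By Lemma \ref{lines}, varying only $\beta_1,\beta_2,\beta_3$ produces $\gg B_1^2\geq T_0$ classes modulo any given line in $\Pi$, without changing the third coordinate. This settles the other planes. Combined with the previous count, it also settles the lines in $\Pi$.

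Finally, let $U$ be a line not contained in $\Pi$. It suffices to show that each coset of $U$ contains $O(T_0)$ of our points. If $U=0\times\CC$, a coset contains $O(B_2B_3)$ of them. Otherwise, the points in a coset are determined by their $\alpha$. These $\alpha$ lie on a real line, because the third coordinate is injective on the coset and takes integer values. So there are $O(B_1)$ of them. Both $B_2B_3$ and $B_1$ are at most $T_0$.

Thus (\ref{hyp}) holds with $T\asymp T_0$. Proposition \ref{interp} gives $\gg T_0^3x^{-\eta/3}$ lattice points of $C\calB$ whose images are distinct and $T_0x^{\eta/3}$-interpolating. Cut the range of $(\beta_1,\beta_2,\beta_3)$ into $O((B_1/y)^3)$ cubes of side $y$. Keep the cube containing the most points, and translate it to the origin.
\end{proof}

\subsection{Proof of Proposition \ref{independent}}
An element $(\beta^{(1)},\dots,\beta^{(r)})$ of $Z^r$ gives six vectors $b_i:=(\beta_i^{(j)})_j\in\ZZ^r$. Consider the twelve products $b_i\cdot b_k$ with $i\leq3$ and $i<k\leq6$. Each is $O(x^2)$, so there is a set $\calR_0\subseteq Z^r$ with $|\calR_0|\gg x^{-24}|Z|^r$ on which all twelve are constant.

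We first choose vectors $b_1',\dots,b_6'\in\ZZ^c$, the same for all of $\calR_0$, that cancel these products. Reserve $\lceil1/\eta\rceil+2$ coordinates for each of the twelve pairs $(i,k)$. In these coordinates, let $b_i'$ have entries $y,1,q,\dots,q^j$, where $q^j\leq y<q^{j+1}$. Let $b_k'$ have as entries the quotient of $-b_i\cdot b_k$ by $y$, followed by the base $q$ digits of the remainder. All other entries in these coordinates are zero. Then $b_i'\cdot b_k'=-b_i\cdot b_k$. Since $q\leq y,B_1,B_2,B_3$, each $b_k'$ satisfies the same size bound as $b_k$.

Let $a:=\lceil Cy^2/\ell\rceil$ with $C$ a large constant. Using the last twelve coordinates and Lagrange's four square theorem, we can arrange that
\[
|b_1|^2+|b_1'|^2=2a\ell-a^2,\qquad |b_i|^2+|b_i'|^2=2a\ell+a^2\quad(i=2,3),
\]
still with entries $O(y)$. Writing $(b,b')$ for a vector of $\ZZ^r\oplus\ZZ^c=\ZZ^d$, define
\begin{gather*}
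\ell f(w_1):=(\ell-a)w_1+(b_1,b_1'),\qquad \ell f(w_i):=(\ell+a)w_i+(b_i,b_i')\quad(i=2,3),\\
\ell z_k:=(b_{3+k},b_{3+k}')\quad(k=1,2,3).
\end{gather*}
This is a datum. We now regard $\calR_0$ as a set of data.

For $j\leq r$, let $\alpha^{(j)}$ be the endomorphism attached to $\beta^{(j)}$. The $j$-th coordinates in $\CC^d$ of $\ell f(\xi_0)$, $\ell(f(h)+z_1)$ and $\ell(z_1+nz_2-z_3)$ are
\[
\tfrac12\tr(\alpha^{(j)}\xi_0),\qquad \tfrac12\tr\big(\alpha^{(j)}(h+1)\big),\qquad \beta_4^{(j)}+n\beta_5^{(j)}-\beta_6^{(j)}.
\]
The elements $\xi_0$ and $h+1$ form a basis of the endomorphisms of $V_\CC$ that kill $\ker\varpi$. So these three numbers differ from $\lambda(\beta^{(j)})$ by a fixed invertible linear map. The normalization (\ref{chart}) rescales $f(\xi_0)$ by $1+o(1)$ and subtracts a bounded multiple of $f(\xi_0)$ from $f(h)+z_1$. Both scalars depend only on $a$ and $\ell$. Hence on $\calR_0$, each $\lambda(\beta^{(j)})$ is a linear function of the linear coordinates of (\ref{point}), with coefficients $x^{O(1)}$.

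Put $H:=T_0x^{\eta/2}\log x$. Taking products of $r$ polynomials from Lemma \ref{onecoord}, we get holomorphic functions on $\calD$, bounded by $e^{O(H)}$, whose matrix of values on $\calR_0$ is the identity.

Since $\calD\to X$ is an immersion, there are functions $\psi_i\in\mathcal O(X)$ that identify a neighborhood of $o$ with a fixed polydisc. For large $x$, our points lie in the polydisc of half the radius. Truncate the Taylor series of our functions in the $\psi_i$ at a suitable degree $O(H)$. This changes their values by less than $1/(2|\calR_0|)$. So the polynomials of degree $O(H)$ in the $\psi_i$ have rank $|\calR_0|$ on $\calR_0$.

Let $e_1=1,e_2,\dots,e_m$ generate the module in (\ref{finite}). By induction on the degree, every polynomial of degree $O(H)$ in the $\psi_i$ has the form $\sum e_jP_j$, where the $P_j$ are polynomials in the $F_i/F_0$ of degree at most some $T\ll H$. The polynomials of degree at most $T$ in the $F_i/F_0$ therefore have rank at least $|\calR_0|/m$ on $\calR_0$. Take for $\calR$ a maximal subset imposing independent conditions. This proves Proposition \ref{independent}.

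\section{Reductions of the family}\label{reductions}

Keep the notation of \S\ref{setup}. We first describe the framed abelian variety of a datum in terms of $E$.

\subsection{Setup}\label{arith}
Take a datum. There is a $g\in G(\QQ)$ with $g^{-1}wg=f(w)$ for all $w\in W$ that is a product of at most eight vectors of $L_0$ with coordinates $x^{O(1)}$. Indeed, a vector can be moved to any other vector of the same non-zero norm by reflecting in their difference, or else in their sum and then in the second vector. Do this for the three basis vectors in turn, and use a reflection fixing $W$ to correct the parity. Fix such a $g$ for each datum. The multiplier $\nu(g)$ is a non-zero integer of size $x^{O(1)}$. Define
\[
L:=gL_0g^{-1},\qquad R:=L\cap\QQ^d,\qquad \tilde z_k:=gz_kg^{-1}.
\]
Then $\ell W\subseteq L$, $\tilde z_k\in\ell^{-1}R$ and $|\ell\tilde z_k|\ll B_k$.

Transport the point (\ref{point}) by $g$. The underlying abelian variety $A$ becomes the one isogenous to $A_0$ with homology lattice $g\Lambda$, polarized by $\nu(g)^{-1}$ times the form on $\Lambda$. By (\ref{hacts}), the two operators on $\Lie A=\Lie E\otimes M$ become
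\begin{equation}\label{frames}
u=Q^{-1}(\iota+\tilde z_1),\qquad u'=Q^{-1}(\tilde z_1+n\tilde z_2-\tilde z_3).
\end{equation}
These come from elements of $\End(M_\QQ)$. In particular, $(A,u,u')$ is defined over $\overline\QQ$.

Let $\calS$ be the set of $\p\in\Sigma_E(x)$ with the following properties:
\begin{itemize}
\item the norm of $\p$ is a prime $p>x^{1/2}$ with $p\neq\ell$, and $E$ is ordinary at $\p$;
\item $n$ divides $|E(\FF_\p)|=p+1-t$;
\item the integer $D:=4p-t^2$ satisfies $\Delta/2<D\leq\Delta$ and $\ell\nmid D$.
\end{itemize}
A datum is \textbf{good} at $\p\in\calS$ if $p\nmid\nu(g)$. In that case, $A\to A_0$ has degree prime to $p$. So $(A,u,u')$ has good reduction over the maximal unramified extension of $K_\p$.

\begin{proposition}\label{few}
There is a constant $C_\eta$, depending on $\eta$ but not on $r$, with the following property. Let $\mathfrak P$ be a place of $\overline\QQ$ over a prime $\p\in\calS$. Then the reductions at $\mathfrak P$ of the data that are good at $\p$ fall into at most
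\[
x^{C_\eta}\big(\Omega x^{-2\eta/3}\big)^r
\]
isomorphism classes of framed abelian varieties over $\overline\FF_p$.
\end{proposition}

\subsection{The Frobenius vector}
Let $\overline E$ be the reduction of $E$ at $\mathfrak P$, and let $\varphi$ be its Frobenius endomorphism. A hat will denote tensoring with $\widehat\ZZ^p$. The place $\mathfrak P$ identifies the prime-to-$p$ Tate module of $\overline E$ with $\widehat V$. So
\[
w:=2\varphi-t
\]
is an element of $\widehat W$, and $(w,w)=D$. Since $E$ is ordinary at $\p$, we have $p\nmid D$. Hence
\[
U:=\ZZ_{(p)}w\oplus\ZZ_{(p)}^d
\]
is a positive definite unimodular $\ZZ_{(p)}$-lattice. It maps to $\End(\overline E\otimes M)\otimes\ZZ_{(p)}$, with $w$ acting as $w\otimes\iota$. On Tate modules, this action agrees with the one given by the inclusion $U\subseteq L_0\otimes\Af^p$.

Take a good datum. Set $(t_1,t_2,t_3):=(t,\,|E(\FF_\p)|/n,\,1)$, and define
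\[
S:=\{aw+v\in U\cap\widehat L:\ a\in\ell^{-1}\ZZ,\ v\in\ZZ_{(p)}^d\},\qquad s_k:=\tilde z_k+\frac{t_k}{D}\,w\in U.
\]

\begin{lemma}\label{special}
\noindent
\begin{enumerate}[(a)]
\item The group $S$ is an integral lattice with $S\otimes\ZZ_{(p)}=U$, and $\det S$ divides $\ell^4D$.
\item We have $\ell s_k\in S^\vee$ and $|\ell s_k|\ll B_k\log x$.
\item The reductions of $Qu$ and $Qu'$ are the actions of $s_1$ and $s_1+ns_2-s_3$ on $\Lie(\overline E\otimes M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The datum is good, so $R\otimes\ZZ_{(p)}=\ZZ_{(p)}^d$ and $S\cap\QQ^d=R$. Also $\ell w\in S$. So $S$ is a lattice with $S\otimes\ZZ_{(p)}=U$, and $\det S$ equals $D\det R$ up to a power of $\ell$. The form on $S$ takes values in $\ZZ_{(p)}\cap\widehat\ZZ^p=\ZZ$.

In a unimodular lattice, a primitive non-degenerate sublattice and its orthogonal complement have the same determinant up to a unit. The complement of $R$ in $L$ contains $\ell W$, so $\det R$ is a power of $\ell$. Thus the prime-to-$\ell$ part of $\det S$ is $D$.

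If $aw+v\in L\otimes\ZZ_\ell$ with $a\in\QQ_\ell$ and $v\in\QQ_\ell^d$, then pairing with $\ell w$ gives $a\in\ell^{-1}\ZZ_\ell$, since $\ell\nmid D$. So $S\otimes\ZZ_\ell$ is primitive in $L\otimes\ZZ_\ell$. Its complement contains $\ell$ times the unimodular rank two lattice $w^\perp\cap(W\otimes\ZZ_\ell)$. So the $\ell$-part of $\det S$ divides $\ell^4$.

(b) We have $\ell\tilde z_k\in S$, and $(w/D,aw+v)=a\in\ell^{-1}\ZZ$ for $aw+v\in S$. This gives the first claim. For the second, use $|t_k|\ll B_k/q$ and $\ell/D^{1/2}\ll q\log x$.

(c) Frobenius acts as zero on $\Lie\overline E$, so $w$ acts on $\Lie(\overline E\otimes M)$ as $-t\iota$. Since $D\equiv-t^2\pmod p$, the vector $(t/D)w$ acts as $\iota$. Moreover, $t_1+nt_2-t_3=p$. Now compare with (\ref{frames}).
\end{proof}

\subsection{Proof of Proposition \ref{few}}
In this proof, the exponents in $x^{O(1)}$ are absolute.

We first count the lattices $S$. A Minkowski reduced Gram matrix of $S$ has diagonal entries $a_1\leq\dots\leq a_{d+1}$ with $\prod a_i\ll\ell^4\Delta$. There are $O((\ell^4\Delta)^2)$ such diagonals. For each, the number of choices for the other entries is $\ll\prod_{i<j}a_i\leq(\prod a_i)^{d/2}$. An isometry between two of our lattices extends to an automorphism of $U$. So the lattices $S$ lie in
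\begin{equation}\label{countS}
\ll x^{O(1)}(\ell^2\Delta^{1/2})^d
\end{equation}
orbits under $\SO(U)$.

Fix one of these lattices $S_0$. For each datum in its orbit, choose $\gamma\in\SO(U)$ with $\gamma S=S_0$. By the Cartan--Dieudonn\'e theorem, $\gamma$ is induced by an even product $\tilde\gamma$ of vectors of $U$ of unit norm. This $\tilde\gamma$ is a prime-to-$p$ quasi-isogeny of $\overline E\otimes M$ that multiplies the polarization by a positive rational number. On Tate modules, it is an element of $G(\Af^p)$ that acts as $\gamma$ on $U$ and trivially on the orthogonal complement of $U$.

Transport the reduction of $(A,u,u')$ by $\tilde\gamma$. By Lemma \ref{special}(c), its isomorphism class is determined by the vectors $\gamma s_1,\gamma s_2,\gamma s_3$ together with the Tate lattice $\tilde\gamma g\widehat\Lambda$ up to scaling by $\ZZ_{(p)}^\times$. We count each in turn.

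The vector $\ell\gamma s_k$ lies in $S_0^\vee$ and has length $O(B_k\log x)$. The lattice $S_0^\vee$ consists of at most $\ell^4D$ cosets of $S_0$, and distinct points of a coset are at distance at least $1$. So the number of possible triples of vectors is
\begin{equation}\label{counts}
\ll x^{O(1)}\big(B_1B_2B_3(\log x)^3\big)^d.
\end{equation}

By Lemma \ref{lift}, it remains to count the lattices $L':=\tilde\gamma\widehat L\tilde\gamma^{-1}$. Each $L'$ is integral and contains the fixed lattice
\[
N:=\widehat S_0\oplus\ell(w^\perp\cap\widehat W).
\]
So $L'/N$ is a subgroup of $N^\vee/N$, which has order at most $(\ell^4D)^2$. It is also a quotient of $\widehat L/\widehat R$, and hence is generated by three elements. There are therefore at most $(\ell^4D)^6=x^{O(1)}$ possibilities for $L'$.

Multiply this bound by (\ref{countS}) and (\ref{counts}). We have
\[
\ell^2\Delta^{1/2}B_1B_2B_3(\log x)^3\ll\Omega\,(\log x)^5/q,
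\]
and $d-r=c$ depends only on $\eta$. The proposition follows.

\section{Proof of Theorem \ref{mainthm}}\label{pfmain}

We may assume that $x$ is large. Let $\eta:=\min(\eps/4,1/200)$ and $q:=\lceil x^\eta\rceil$. The theorem is trivial for $n<q^3$, and it follows from (\ref{hasse}) for $n>x^{3/4}$. So assume that $q^3\leq n\leq x^{3/4}$.

There are $O(x^{1/2})$ primes $\p$ whose residue characteristic is at most $x^{1/2}$. The remaining $\p\in\Sigma_E(x)$ have prime norm $p$, and $p$ is unramified in $K$. If such a $\p$ is supersingular, then $|E(\FF_\p)|=p+1$, so the supersingular primes contribute $O(x/n)$.

Suppose that $E$ has complex multiplication. At an ordinary prime, $|E(\FF_\p)|$ is the norm of $\varphi-1$ from a fixed imaginary quadratic field. Each value is therefore taken $O(x^\eps)$ times, and these primes contribute $O(x^{1+\eps}/n)$. So we may assume that $E$ has no complex multiplication.

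Let $\Delta$ run over the powers of $2$ up to $8x$. For each $\Delta$, choose two primes $\ell$ as in \S\ref{setup}. Their product exceeds $\Delta$, so every positive integer $D\leq\Delta$ is prime to one of them. The resulting $O(\log x)$ sets $\calS$ contain all but $O(\log x)$ of the primes left to count. The theorem thus follows from the next lemma.

\begin{lemma}
We have $|\calS|\ll x^{1+3\eta}n^{-1/3}$.
\end{lemma}

\begin{proof}
Fix $r$ with $r\eta/6>C_\eta+26$, and take $\calR$ and $T$ from Proposition \ref{independent}. By Proposition \ref{few}, at each place over a prime $\p\in\calS$, the good data have at most $|\calR|/2$ non-isomorphic reductions.

Let $K'/K$ be a finite extension over which all members of $\calR$ are defined and semistable. Choose $|\calR|$ monomials of degree $T$ whose matrix of values on $\calR$ is invertible. Its determinant $\Theta$ is a non-zero element of the line $\bigotimes_{\calR}\omega_A^{\otimes a_0T}$. Give each place $v$ of $K'$ the weight $d_v:=[K'_v:\QQ_v]/[K':\QQ]$.

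Each $A$ has an isogeny of degree $x^{O(1)}$ to $A_0$. By Faltings' inequality $h_F(A)\leq h_F(A_0)+\frac12\log(\text{degree})$ \cite{Fa}, its stable height satisfies $h_F(A)\leq O(\log x)$. So the product formula gives
\begin{equation}\label{lower}
\sum_vd_v\log\|\Theta\|_v=-a_0T\sum_{\calR}h_F(A)\geq-O(|\calR|T\log x).
\end{equation}

We now bound the same sum from above. The operators (\ref{frames}) come from endomorphisms of $A$ once they are multiplied by $Q\ell\nu(g)=x^{O(1)}$. At every infinite place, the Hodge metric on $\Lie A$ is a multiple of the product metric on $\Lie E\otimes M$, so their norms are $O(1)$. Expanding $\Theta$ and using (\ref{local}) and $|\calR|\leq x^{O(1)}$, we get local upper bounds for $\log\|\Theta\|_v$ whose weighted sum is $O(|\calR|T\log x)$.

These bounds improve at a place $v$ over $\p\in\calS$. Let $b_\p$ be the number of members of $\calR$ that are not good at $\p$. The rows of the good data have integral entries in the maximal unramified extension of $K_\p$, in which $p$ is a uniformizer. Two such rows with isomorphic reductions are congruent modulo $p$ up to a unit factor. By row operations, we can therefore make at least $|\calR|/2-b_\p$ of them divisible by $p$. This lowers the bound at $v$ by at least $\frac12(|\calR|/2-b_\p)\log x$.

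The weights of the places over $\p$ add up to $1/[K:\QQ]$. Each $\nu(g)$ has $O(1)$ prime factors larger than $x^{1/2}$, so $\sum_{\p\in\calS}b_\p\ll|\calR|$. Therefore,
\begin{equation}\label{upper}
\sum_vd_v\log\|\Theta\|_v\leq O(|\calR|T\log x)-\frac{|\calS|\,|\calR|\log x}{4[K:\QQ]}.
\end{equation}
Comparing (\ref{lower}) and (\ref{upper}) gives $|\calS|\ll T\leq x^{1+3\eta}n^{-1/3}$.
\end{proof}

\section{Proofs of Theorems \ref{tails} and \ref{densities}}\label{pfapps}

In this section, the value of $\eps$ may change from line to line.

\subsection{Proof of Theorem \ref{tails}}
Since $k/3>1$, Theorem \ref{mainthm} gives
\begin{equation}\label{tail1}
\sum_{m>y}\pi_E(x;m^k)\ll x^{1+\eps}y^{1-k/3},
\end{equation}
which proves (a). Each $|A(\FF_\q)|$ with $\q\in\Sigma_A(x)$ has $O(x^\eps)$ divisors, so
\begin{equation}\label{divisor}
\sum_{n\geq1}\pi_A(x;n)\ll x^{1+\eps}.
\end{equation}
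Together with Theorem \ref{mainthm}, this yields
\begin{equation}\label{tail2}
\sum_{n>y}\pi_E(x;n)\pi_A(x;n)\ll x^{2+\eps}y^{-1/3},
\end{equation}
which proves (b).

\subsection{Proof of Theorem \ref{densities}}
We may use the same $\kappa$ and $\theta\geq0$ for $E$ and $A$. For $n\leq y$ and $x=y^{(\kappa+2)/(1-\theta)}$, the error term in (C) is $O(x/y^2)$. So Theorem \ref{mainthm} and (\ref{divisor}) imply
\[
\delta_E(n)\ll n^{-1/3+\eps}\qquad\text{and}\qquad\sum_{n\leq y}\delta_A(n)\ll y^\eps.
\]
Hence both series in the theorem converge absolutely, and their tails beyond $y$ are $O(y^{-1/3+\eps})$.

By M\"obius inversion, the two quantities to be counted are
\[
\sum_{m\geq1}\mu(m)\pi_E(x;m^k)\qquad\text{and}\qquad\sum_{n\geq1}\mu(n)\pi_E(x;n)\pi_A(x;n).
\]
Split each sum at $y=x^\delta$. For a sufficiently small fixed $\delta>0$, hypothesis (C) evaluates the terms up to $y$ with a power saving. The other terms are bounded by (\ref{tail1}) and (\ref{tail2}), applied with $\eps<\delta/6$. This completes the proof.

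\end{document}
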